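# Shadow complexity is almost linear in the Gromov norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** D. Thurston conjectured that the shadow complexity of a 3-manifold $M$ is at most linear in its Gromov norm $\|M\|$. The best known upper bound, due to Costantino and Thurston, is quadratic. We prove the bound $O(\|M\|\log^3\|M\|)$, both for shadow complexity and for stable map complexity. The growth exponent of each invariant is therefore exactly 1. We also show that a 3-manifold with $n$ tetrahedra bounds a simply connected 4-manifold with $O(n\log^3 n)$ simplices, and that PL null-bordisms of bounded geometry need only polylogarithmic overhead in every dimension.

## 1. Introduction

Let $M$ be a compact connected oriented 3-manifold whose boundary is empty or a union of tori. Its *shadow complexity* $\operatorname{sc}(M)$ is the least number of vertices of a Turaev shadow of $M$. Its *stable map complexity* $\operatorname{smc}(M)$ is the least value of $|\mathrm{II}^2(g)|+2|\mathrm{II}^3(g)|$ over stable maps $g\colon M\to\mathbb R^2$ without cusps, with the boundary conventions of [IK]. Fibres of types $\mathrm{II}^2$ and $\mathrm{II}^3$ are those with two indefinite fold points in one connected component. Ishikawa and Koda [IK] showed that $\operatorname{smc}$ equals branched shadow complexity. In particular $\operatorname{sc}\le\operatorname{smc}$.

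### Previous results

D. Thurston conjectured that $\operatorname{sc}(M)$ lies between two constant multiples of $\|M\|$ [Oh, Conjecture 12.10]. Costantino and Thurston [CT] proved
$$\frac{v_{\rm tet}}{2v_{\rm oct}}\|M\|\le \operatorname{sc}(M)\le C\|M\|^2, \tag{1}$$
where $v_{\rm tet}$ and $v_{\rm oct}$ are the volumes of the regular ideal tetrahedron and octahedron. I know of no later improvement of the exponent 2. For the related problem of counting crossings in planar surgery diagrams, their quadratic bound is sharp [La].

They also showed that a closed 3-manifold with $n$ tetrahedra bounds a simply connected 4-manifold with $O(n^2)$ simplices.

In all dimensions, Gromov [Gr] suggested that a null-bordant manifold of bounded geometry and volume $n$ has a null-bordism of volume $O(n)$. The best known bound is $O(n^{1+\varepsilon})$ for every $\varepsilon>0$. It is due to Chambers, Dotterrer, Manin and Weinberger [CDMW] in the smooth case and to Manin and Weinberger [MW] in the PL case. See [Li] for a recent account.

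### New results

Write $\lg x=\log_2(2+x)$.

**Theorem A.** *There is a universal constant $C$ such that every compact connected oriented 3-manifold $M$ with empty or toral boundary satisfies*
$$\operatorname{sc}(M)\le \operatorname{smc}(M)\le C\,\|M\|\,\lg^3\|M\|.$$

With the lower bound in (1), this determines the growth exponent:
$$\sup_{\|M\|\le x}\operatorname{sc}(M)=x^{1+o(1)},\qquad \sup_{\|M\|\le x}\operatorname{smc}(M)=x^{1+o(1)}.$$
It proves Thurston's conjecture up to the factor $\lg^3\|M\|$. I do not remove that factor, so the exactly linear statement remains open.

Theorem A comes from an efficient surgery presentation on the double of a handlebody. Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Let $\lambda\colon\Sigma\to[0,\infty)$ be smooth and vanish exactly on $\partial\Sigma$, with $d\lambda\ne0$ there. Put
$$D_\Sigma=\{(x,s,t)\in\Sigma\times\mathbb R^2: s^2+t^2=\lambda(x)\}.$$
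This is the double of the handlebody $H_\Sigma=\{(x,s):s^2\le\lambda(x)\}$. A link in $D_\Sigma$ *has $c$ crossings* if it projects to a generic immersed curve in $\operatorname{int}\Sigma$ with $c$ double points.

**Theorem B.** *Let $M$ be a closed connected oriented 3-manifold triangulated with $n$ tetrahedra. Let $J$ be a link, possibly empty, contained in the dual graph.*

1. *There are a surface $\Sigma$ and a link $\Lambda\sqcup J'\subset D_\Sigma$ with $O(n\lg^3n)$ crossings such that integral surgery on $\Lambda$ turns $(D_\Sigma,J')$ into $(M,J)$.*
2. *$M$ bounds a simply connected PL 4-manifold with $O(n\lg^3n)$ simplices.*

For a finite simplicial complex $K$, let $\#K$ be its number of simplices. Its *degree* is the largest number of simplices containing one vertex. A *filling* of a closed triangulated PL manifold $K$ is a compact triangulated PL manifold whose boundary complex is $K$.

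**Theorem C.** *For all $d$ and $D$ there is a constant $C$ with the following property. Every null-bordant closed triangulated PL $d$-manifold $K$ of degree at most $D$ has a filling $W$ of degree at most $C$ with*
$$\#W\le C\,\#K\,(\lg \#K)^{(d+1)^2}.$$
*This holds for both oriented and unoriented bordism.*

### Method and sources

A related argument is Iwakura's use [Iw] of Levine's gluing construction. He doubles a submersion defined on a manifold with boundary, counts the singular fibres of the double locally, and obtains a lower bound for that count in terms of simplicial volume. A double also appears in our upper bound. The double of a submersion $H_\Sigma\to\mathbb R^2$ has no fibres of type $\mathrm{II}^2$ or $\mathrm{II}^3$, and a link can be added to its fold set at a bounded cost per crossing (§8).

The main work is to find a link with few crossings. We fill the fundamental cycle of $M$ in a product of trees (§3), turn the filling into a 4-manifold by gluing blocks (§§4–5), and trade away the unwanted handles (§§6–7).

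Several other ideas are borrowed. Sparse substitutes for cones go back to Berdnikov [Be]; see [Y+] for an exposition for graphs. The constructions of §§3 and 6 are variants of that idea. Rounding real fillings to integral ones is used in [CDMW]. The block systems of §4 are in the style of [BRS]. Cycle bases of low congestion are used to build manifolds in [FH].

## 2. Conventions and quoted results

The word "bounded" and the notation $O(\cdot)$ refer to constants depending only on the dimension and the degree bound of the input. There are finitely many complexes of bounded size. A PL construction on such a complex can therefore be fixed once for each isomorphism type, and it then has bounded size.

We always take the boundary of a filling to be a full subcomplex. This is arranged by starring the other simplices in decreasing order of dimension, which changes size and degree by bounded factors.

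We use the following known results.

**(F1)** A triangulated closed 3-manifold with $n$ tetrahedra has a triangulation of universally bounded degree with $O(n)$ tetrahedra [MW, proof of Corollary 2.1, following Gromov]. That construction starts from the barycentric subdivision and replaces only the open stars of the edge barycentres and of the original vertices. So the original dual graph remains a subcomplex.

**(F2)** (Jørgensen–Thurston; see [KR].) A compact oriented 3-manifold $N$ whose interior is hyperbolic of finite volume contains a link whose exterior has a triangulation with $O(\operatorname{vol}N)$ tetrahedra.

**(F3)** The invariant $\operatorname{smc}$ equals branched shadow complexity. It does not increase under Dehn filling, and it is subadditive under connected sums and torus sums [IK, §2]. It vanishes on graph manifolds [Sa, IK].

**(F4)** By geometrization, $M$ splits along spheres and tori into Seifert pieces and hyperbolic pieces $N_i$, and $\|M\|=\sum_i\operatorname{vol}(N_i)/v_{\rm tet}$.

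**(F5)** (Lovász local lemma [AS].) Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $r$ of the others. If $eq(r+1)\le1$, then with positive probability none of them occurs.

## 3. Filling cycles in products of trees

Let $T$ be the infinite rooted binary tree with edges of length 1. A *ray* is an isometric embedding $\omega\colon[0,\infty)\to T$ that starts at the root. A uniformly random ray passes through a given vertex of depth $k$ with probability $2^{-k}$.

For $a=(a_0,\dots,a_p)\in[0,\infty)^{p+1}$, write $|a|=\sum a_i$. Each point of $T^{p+1}$ has such a vector as its *depth*. For an integer $m\ge2$, put
$$\Delta^p_m=\{a:|a|\le m\},\qquad B^p_m=\{t\in T^{p+1}:|\operatorname{depth}t|\le m\}.$$
Both spaces have dimension $p+1$.

Triangulate $\Delta^p_m$ by the hyperplanes $a_i+a_{i+1}+\dots+a_j\in\mathbb Z$, for $i\le j$. This is the Freudenthal triangulation in the coordinates $a_0+\dots+a_j$. Its vertices are the integer points, and each simplex lies in a unit cube. Pull it back to $B^p_m$ by the depth map.

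The complex $B^p_m$ is contractible and has bounded degree. At most $(k+1)^p2^k$ vertices of $T^{p+1}$ have $|\operatorname{depth}|=k$, so
$$\#B^p_m=O(2^mm^p).$$

Let $K$ be a complex whose vertices are coloured $0,\dots,p$, with adjacent vertices coloured differently. Assign a ray $\omega_v$ to each vertex $v$. Let $\eta$ be a simplex with vertices $v_i$, $i\in I$, indexed by colour. For $a\in\Delta^p_m$ supported in $I$, define $\varphi_\eta(a)\in B^p_m$ by
$$\varphi_\eta(a)_i=\begin{cases}\omega_{v_i}(a_i),&i\in I,\\ \text{the root},&i\notin I.\end{cases}$$
These maps are simplicial embeddings, compatible with passing to faces.

Identify $\eta$ with $\{a:\operatorname{supp}a\subset I,\ |a|=m\}$. This defines a subdivision $K_m$ of $K$ and a simplicial map
$$f\colon K_m\to B^p_m$$
that is injective on each simplex. If $K$ has bounded degree, so does $K_m$.

Orient the $p$-simplices by their colours. Let $z=\sum z_\sigma\sigma$ be a reduced $p$-cycle with coefficients in an abelian group. The cycle condition reads
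$$\sum_{\sigma\supset\eta}z_\sigma=0\quad\text{for every $(p-1)$-simplex }\eta, \tag{2}$$
where $\eta$ is empty if $p=0$. The restriction of $\varphi_\sigma$ to the face $a_i=0$ depends only on the facet of $\sigma$ that omits colour $i$. By (2), the contributions of these faces cancel. So, for a suitable orientation of $\Delta^p_m$,
$$c=\sum_\sigma z_\sigma\,(\varphi_\sigma)_*[\Delta^p_m]\quad\text{satisfies}\quad\partial c=f_*z. \tag{3}$$
Here $z$ also denotes its subdivision.

**Lemma 1.** *Fix $p$, a degree bound, an abelian group $A$ and a finite set $A_0\subset A$. There is a finite set $A_1\subset A$ with the following property. Let $X$ satisfy the degree bound, and let $z$ be a reduced $p$-cycle of $X$ with coefficients in $A_0$. Then $X$ is a subcomplex of a complex $X'$ of bounded degree, with*
$$\#X'=O(\#X\,\lg^{2p+1}\#X),$$
*in which $z$ bounds a chain with coefficients in $A_1$.*

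*Proof.* We may assume that $A_0$ generates $A$, so $A$ is the sum of $\mathbb Z^r$ and a finite group. Let $K$ be the barycentric subdivision of the $p$-skeleton of $X$, coloured by dimension, and put $N=\#K$. Let $m\ge2$ be least with $2^m\ge C_0N(m+1)^p$, where $C_0$ is a large constant. Then $m=O(\lg N)$ and $2^m=O(N\lg^pN)$.

*Step 1: choosing the rays.* Choose the rays independently at random. Consider disjoint simplices $\eta,\eta'$ with the same colour set $I$, and an integer vector $a$ with support $I$ and $|a|=m$. The event $\varphi_\eta(a)=\varphi_{\eta'}(a)$ has probability $2^{-m}$. It shares a ray with $O(N(m+1)^p)$ other such events. By (F5), if $C_0$ is large, we can fix the rays so that none of these events occurs.

The simplices with a given colour set and a given image at $a$ then meet pairwise, so their number is bounded. Thus $f$ is bounded-to-one on vertices. It follows that, for every vertex $\beta\in B^p_m$ of depth $a$,
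$$\#\{\sigma:\dim\sigma=p,\ \varphi_\sigma(a)=\beta\}=O(2^{m-|a|}). \tag{4}$$
Indeed, there are $2^{m-|a|}$ ways to extend $\beta_0$ by $m-|a|$ steps, and each is realized by boundedly many $\sigma$.

*Step 2: averaging.* Regard $B^p_m$ as the part of $B^{p+1}_m$ where the last coordinate is the root. For a ray $\omega$, put
$$\psi_{\sigma,\omega}(a)=\bigl(\varphi_\sigma(a),\ \omega(m-|a|)\bigr),\qquad c_\omega=\sum_\sigma z_\sigma(\psi_{\sigma,\omega})_*[\Delta^p_m].$$
Each $\psi_{\sigma,\omega}$ is a simplicial embedding. As in (3), $\partial c_\omega=f_*z$.

The torsion part of $c_\omega$ already has coefficients in a fixed finite set. We treat each integer coordinate separately, so assume now that $A=\mathbb Z$.

Let $\bar c$ be the average of $c_\omega$ over a random ray $\omega$. Consider a $(p+1)$-simplex with a vertex $(\beta,t)$, where $\beta$ has depth $a$. It occurs in $\psi_{\sigma,\omega}(\Delta^p_m)$ only if $\varphi_\sigma(a)=\beta$ and $\omega(m-|a|)=t$. The second condition has probability at most $2^{|a|-m}$. By (4), the coefficients of $\bar c$ are bounded.

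*Step 3: rounding.* Fix one ray $\omega$. Since $B^{p+1}_m$ is contractible, $\bar c-c_\omega=\partial u$ for a real chain $u$. Round its coefficients down to get $\lfloor u\rfloor$. The chain
$$c_\omega+\partial\lfloor u\rfloor=\bar c-\partial(u-\lfloor u\rfloor)$$
is integral and has boundary $f_*z$. Its coefficients are bounded because $B^{p+1}_m$ has bounded degree.

*Step 4: attaching to $X$.* Join $X$ to $B^{p+1}_m$ by three successive cylinders:

- the simplicial mapping cylinder of a simplicial approximation $K\to X$ to the inclusion;
- the triangulation of $K\times[1,m]$, with ends $K$ and $K_m$, that is given over each simplex by the region $1\le|a|\le m$;
- the simplicial mapping cylinder of $f$.

Each cylinder has bounded degree. Each carries a homology with bounded coefficients between the images of $z$ at its two ends. The union $X'$ has size
$$O(\#X+Nm^{p+1}+2^mm^{p+1})=O(\#X\lg^{2p+1}\#X).\qquad\blacksquare$$

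## 4. Gluing blocks, and the proof of Theorem C

We treat the oriented case. In the unoriented case, ignore all signs. Let $\Omega_j$ be the $j$-dimensional PL bordism group.

Let $K$ be a closed triangulated $d$-manifold. Let $f\colon K\to X$ be simplicial and injective on each simplex. Form the cone $X*\infty$, orient its simplices, and write $[\rho:\tau]$ for incidence numbers.

Let $U$ be a set of simplices of $X*\infty$ that is closed under passing to cofaces. A *block system* over $U$ is a complex that is the disjoint union of the interiors of subcomplexes $F_\tau$, $\tau\in U$. Each *block* $F_\tau$ is a compact oriented manifold, possibly empty, of dimension $d+1-\dim\tau$. We require
$$\partial F_\tau=L_\tau:=\bigcup_{\rho>\tau}F_\rho,\qquad \partial[F_\tau]=\sum_\rho[\rho:\tau]\,[F_\rho].$$

We always start from the following system. For $\tau\in X$, let $F_{\tau*\infty}$ be the union of the dual cells of the simplices of $K$ that map onto $\tau$. These cells lie in the barycentric subdivision $\operatorname{sd}K$, and they are disjoint because $f$ is injective on simplices. Poincaré duality supplies the orientations. We then add blocks for the simplices of $X$ in decreasing order of dimension. The vertex $\infty$ never receives a block.

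**Lemma 2.**

1. *If all proper cofaces of $\tau\in X$ have blocks, then $L_\tau$ is a closed oriented manifold of dimension $d-\dim\tau$. Any filling of it can be taken as $F_\tau$.*
2. *If all simplices of $X$ have blocks, then their union $W$ is a filling of $\operatorname{sd}K$.*
3. *If $K$ is null-bordant and all simplices of $X$ of dimension greater than $p$ have blocks, then*
$$o=\sum_{\tau\in X,\ \dim\tau=p}[L_\tau]\,\tau\ \in\ C_p(X;\Omega_{d-p})$$
*is a reduced cycle.*

*Proof.* Let $y$ be a vertex in the interior of $F_\rho$. It lies in $F_\eta$ exactly when $\eta\le\rho$. Its link in $F_\rho$ is a sphere $S$, possibly empty. For $\eta<\rho$, its link in $F_\eta$ is a ball. The boundary of that ball is the union of the links of $y$ in the blocks $F_{\eta'}$ with $\eta<\eta'\le\rho$.

Let $\eta^\vee$ be the cell dual to $\eta$ in the sphere $\partial\rho$. The balls $S*\eta^\vee$ have the same dimensions and the same incidence pattern. A PL homeomorphism between the boundaries of two balls extends over the balls. So the two systems are PL homeomorphic, by decreasing induction on $\dim\eta$.

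The link of $y$ in $L_\tau$ is therefore $S*\partial\tau^\vee$, which is a sphere. Its link in $W$ is $S*\bigcup v^\vee$, where $v$ runs over the vertices of $\rho$ other than $\infty$. This is a sphere if $\infty\notin\rho$ and a ball if $\infty\in\rho$.

The chain $\sum_\rho[\rho:\tau][F_\rho]$ is a cycle, since $\partial^2=0$ in $X*\infty$. It orients $L_\tau$. The chain $\sum_{v\in X}[F_v]$ has boundary $\pm[\operatorname{sd}K]$ and orients $W$. This proves (1) and (2).

For (3), temporarily let $F_\tau$ be the cone on $L_\tau$ for every $p$-simplex $\tau\in X$ with $L_\tau$ nonempty. The link argument still applies at every vertex other than the cone points. For $\eta\in X$ of dimension $p-1$, delete small conical neighbourhoods of the cone points from $L_\eta$. The result is a bordism showing that $\sum_\tau[\tau:\eta][L_\tau]=0$. If $p=0$, the same deletion in $W$ gives $\sum_v[L_v]=\pm[K]=0$. $\blacksquare$

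*Proof of Theorem C.* Start with $X=K$ and $f=\mathrm{id}$, and proceed through $p=d,d-1,\dots,0$. At the start of stage $p$, the complex $X$ has bounded degree, all its simplices of dimension greater than $p$ have blocks, and every block has bounded size.

For $\dim\tau=p$, the manifolds $L_\tau$ then have bounded size. So the cycle $o$ of Lemma 2 has coefficients in a fixed finite set. Use Lemma 1 to enlarge $X$ so that $o=\partial b$, where $b$ also has coefficients in a fixed finite set. Give empty blocks to the new simplices of dimension greater than $p$ and to the cones on all new simplices.

For each $(p+1)$-simplex $\rho\in X$, add to $F_\rho$ a disjoint closed manifold of bounded size representing $-b_\rho$. Each $L_\tau$ with $\dim\tau=p$ now has bordism class $o_\tau-(\partial b)_\tau=0$. It has bounded size, so it has a filling $F_\tau$ of bounded size. This completes stage $p$.

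Stage $p$ multiplies $\#X$ by $O(\lg^{2p+1}\#K)$, and $\sum_{p=0}^d(2p+1)=(d+1)^2$. Lemma 2 gives a filling of $\operatorname{sd}K$ with bounded degree and the required size. Finally, attach a cylinder with ends $\operatorname{sd}K$ and $K$, triangulated by coning its prisms in increasing order of dimension. $\blacksquare$

## 5. A sharper filling in dimension three

Since the oriented groups $\Omega_1,\Omega_2,\Omega_3$ vanish, in dimension three only the fundamental cycle has to be filled. We now allow large coefficients and exploit their cancellation.

Let $K$ be a closed oriented 3-manifold of bounded degree with $n$ tetrahedra. After a barycentric subdivision we may assume that it is coloured by $0,1,2,3$. Put $m=\lceil\log_2n\rceil$ and $B=B^3_m$, so that $\#B=O(nm^3)$.

**Proposition 3.** *There are a filling $W$ of $\operatorname{sd}K_m$ of bounded degree and a map $\pi$ from the vertices of $W$ to the vertices of $B$ such that:*

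- *adjacent vertices have images at distance at most 2 in the 1-skeleton of $B$;*
- $\sum_x\bigl(1+\#\pi^{-1}(x)\bigr)^{5/4}=O(nm^3)$.

*In particular, $\#W=O(n\lg^3n)$.*

*Proof.* Choose the rays independently at random. Let $f$ and $c$ be as in (3), for the fundamental cycle $z$, so that $z_\sigma=\pm1$. For a vertex $x\in B$, let $\mu(x)$ be the number of vertices of $K_m$ mapped to $x$, and put
$$w(x)=1+\mu(x)+\sum_{\rho\ni x}|c_\rho|.$$
We claim that
$$\mathbb E\sum_xw(x)^{3/2}=O(nm^3). \tag{5}$$

First fix an integer vector $a$ with $|a|=m$ and support $I$. The sum of $\mu(x)^2$ over the vertices $x$ of depth $a$ counts ordered pairs of simplices with colour set $I$ and the same image at $a$. There are $O(n)$ pairs that share a vertex. There are at most $n^2$ other pairs, and each has the same image with probability $2^{-m}\le1/n$. Summing over $a$ gives
$$\mathbb E\sum_x\mu(x)^2=O(nm^3).$$

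Next let $\rho$ be a 4-simplex of $B$. It lies in a unique 4-cube of $T^4$. Let $\beta$ be the deepest vertex of that cube and $a$ its depth, so that $|a|\le m+3$. For a vertex $v$ of colour $i$, let $\chi_v$ be the indicator that $\omega_v$ passes through $\beta_i$. Then $c_\rho=\pm\xi_\beta$, where
$$\xi_\beta=\sum_\sigma z_\sigma\prod_{v\in\sigma}\chi_v=\sum_\sigma z_\sigma\prod_{v\in\sigma}(\chi_v-\mathbb E\chi_v).$$
The second equality follows from (2), applied one colour at a time, because $\mathbb E\chi_v=2^{-a_i}$ depends only on the colour of $v$.

Distinct tetrahedra differ in some vertex, so the centred products are orthogonal. Hence
$$\mathbb E\,\xi_\beta^2\le n2^{-|a|}\le2^{m-|a|},\qquad\text{and so}\qquad \mathbb E|\xi_\beta|^{3/2}\le2^{3(m-|a|)/4}.$$
Each $\beta$ corresponds to boundedly many $\rho$. Therefore
$$\mathbb E\sum_\rho|c_\rho|^{3/2}=O\Bigl(\sum_{k\le m+3}(k+1)^3\,2^k\,2^{3(m-k)/4}\Bigr)=O(2^mm^3).$$
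Since $B$ has bounded degree, (5) follows. Fix rays for which $\sum_x w(x)^{3/2}=O(nm^3)$.

Now build a block system for $f\colon K_m\to B$. For each 4-simplex $\rho$, let $F_\rho$ consist of $|c_\rho|$ points oriented by the sign of $c_\rho$. With the appropriate overall sign convention, the equation $\partial c=f_*z$ says that $L_\tau$ is null-bordant for every 3-simplex $\tau$. At the later stages $L_\tau$ has dimension 1, 2 or 3, so it is automatically null-bordant.

At each stage, fill every $L_\tau$ using Theorem C. Each $L_\tau$ is a union of boundedly many earlier blocks. By induction over the four stages, all blocks have bounded degree, and there is a constant $C$ such that
$$\#F_\tau=O\bigl(w(x)\lg^Cw(x)\bigr)\quad\text{for every vertex }x\in\tau.$$

Let $W$ be the union of the blocks. If a vertex $y$ is interior to $F_\tau$ or to $F_{\tau*\infty}$, with $\tau\in B$, let $\pi(y)$ be any vertex of $\tau$. Every edge of $W$ lies in some block $F_v$, and the images of its endpoints are then equal or adjacent to $v$. Finally,
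$$\bigl(1+\#\pi^{-1}(x)\bigr)^{5/4}=O\bigl(w(x)^{3/2}\bigr).\qquad\blacksquare$$

## 6. A cycle basis of bounded congestion

Graphs may have multiple edges. A *construction* of a connected graph builds it from one vertex by adding edges one at a time. An edge with a new endpoint is a *tree edge*. Every other edge $e$ is assigned a simple cycle $\gamma_e$ consisting of $e$ and earlier edges. The *congestion* is the largest number of these cycles that pass through one edge.

**Lemma 4.** *The 1-skeleton of the manifold $W$ of Proposition 3 is a subgraph of a connected graph $G$ that has bounded degree, $O(nm^3)$ edges, and a construction of bounded congestion.*

*Proof.* Let $Q$ be the graph on the vertices of $B$ in which two vertices are joined if they differ by one step in one coordinate. Construct $Q$ by adding its vertices in increasing order of $|\operatorname{depth}|$. A new vertex has at most four earlier neighbours. The edge to the first is a tree edge, and each further edge closes a square with that one. The congestion is bounded. Vertices adjacent in $B$ are at bounded distance in $Q$.

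At each vertex $x$ of $Q$, attach a path $P_x$ of new tree edges that runs through all the vertices in $\pi^{-1}(x)$. It remains to add the edges of $W$.

Group these edges by the unordered pair $\{x,x'\}$ of images of their endpoints, allowing $x=x'$. For a nonempty group $E$, let $R$ be the simple path formed by $P_x$, $P_{x'}$ and a shortest path in $Q$ from $x$ to $x'$. Each vertex and each edge lies on boundedly many of the paths $R$. We show how to add one group $E$, with $s$ edges, using $O(s\lg s)$ new edges.

*Sorting.* Name the endpoints of each $e\in E$ as $u_e$ and $v_e$. Let $<_0$ order $E$ by the position of $u_e$ along $R$. Number $E$ from $0$ to $s-1$ by the position of $v_e$ along $R$. Break ties arbitrarily in both cases.

Put $k=\lceil\log_2s\rceil$. For $1\le j\le k$, obtain $<_j$ from $<_{j-1}$ by moving to the front the edges whose number has $j$-th least significant bit 0. Keep the relative order within each of the two classes. This is radix sort, so $<_k$ is the numerical order.

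*The new edges.* For $0\le j\le k$, take a new path $R_j$ through vertices $(e,j)$, $e\in E$, in the order $<_j$. For each $e$, take new edges, called *rungs*, forming the path
$$u_e,\ (e,0),\ (e,1),\ \dots,\ (e,k),\ v_e. \tag{6}$$
A *ladder* is a family of rungs between two paths whose endpoints occur in the same weak order on both paths. The rungs from $R$ to $R_0$ form one ladder, and so do those from $R_k$ to $R$. The rungs from $R_{j-1}$ to $R_j$ form at most two ladders, one for each value of the bit.

*The order of construction.*

1. For $j=0,\dots,k$, add the first rung of one ladder leading to $R_j$ from the preceding path, and then add $R_j$. These are all tree edges, and together with $R$ they form a tree.
2. Add the first rung of each remaining ladder, with the cycle that it closes in this tree. With one exception, each such cycle uses only two consecutive paths.
3. Add the other rungs of each ladder in order. Each closes a cycle with the previous rung and the two path segments between them.
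4. Add each $e\in E$, with the cycle that it closes with (6).

Every edge lies on boundedly many of these cycles, and all degrees remain bounded. Since $s=O(\#\pi^{-1}(x))$, the total number of edges added is
$$O\Bigl(\sum_x\bigl(1+\#\pi^{-1}(x)\bigr)^{5/4}\Bigr)=O(nm^3).\qquad\blacksquare$$

## 7. Proof of Theorem B

By (F1), we may assume that the triangulation has bounded degree and that $J$ is a subcomplex. Take $W$ from Proposition 3 and $G$ from Lemma 4. Then $\partial W=M$, and $J$ is a subcomplex of $\partial W$. Put $N=n\lg^3n$.

**Step 1: the graph.** Let $\widehat W$ be $W$ with a cone, of apex $\infty$, attached to its boundary. Let $\widehat G$ be $G$ together with the edges from $\infty$ to the vertices of $\partial W$.

Extend the construction of $G$ to $\widehat G$ using a rooted spanning tree of the 1-skeleton of $\partial W$. The edge from $\infty$ to the root is a tree edge. Add the other edges $\infty v$ with parents before children, and assign to $\infty v$ the triangle through $\infty$, $v$ and the parent of $v$. The congestion remains bounded.

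**Step 2: a 2-handlebody.** In the second barycentric subdivision of $\widehat W$, let $Z_0$ be the union of the stars of the barycentres of the simplices of dimension at least 2. This is a regular neighbourhood of the dual 2-skeleton. It has one handle of index $4-\dim\sigma$ for each such simplex $\sigma$. Each handle has bounded size and meets boundedly many others.

The boundary of $Z_0$ is the frontier of a regular neighbourhood of the 1-skeleton of $\widehat W$. It is therefore a *graph sum*, made of the following pieces:

- for each vertex $v$, the link of $v$ with one open ball removed for each incident edge;
- for each edge $e$, a tube $S_e\times[0,1]$, where $S_e$ is a 2-sphere.

The vertex piece is a punctured $S^3$ if $v\neq\infty$, and a punctured $M$ if $v=\infty$.

Add a 0-handle for each vertex of $G$ not in $W$. For each edge of $G$ not in $W$, add an orientable 1-handle joining the corresponding vertex pieces, with its feet on 0-handles. Call the result $Z$. Then $\partial Z$ is the graph sum along $\widehat G$. In particular, $Z$ is connected.

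Let $H$ be the union of the 0-handles and 1-handles of $Z$. Let $\Lambda_0\subset\partial H$ be the framed attaching link of its 2-handles.

**Step 3: the surgery curves.** Lift each cycle $\gamma_e$ to a knot $\tilde\gamma_e\subset\partial Z$ that runs once through the tube of each edge of $\gamma_e$ and through no other tube. In the piece at $\infty$, let the lift of a triangle follow the corresponding edge of $\partial W$. Place a copy $J'$ of $J$ in that piece, pushed off the removed balls.

By general position, make these curves disjoint, push them off the 2-handles, and make them transverse to the belt spheres of the 1-handles. They then lie in $\partial H$, away from $\Lambda_0$. Put $\Lambda=\Lambda_0\cup\bigcup_e\tilde\gamma_e$.

Because the congestion is bounded, each of these adjustments takes place in a subcomplex of bounded size that carries boundedly many strands. Each such subcomplex meets boundedly many others. So the adjustments can be made in boundedly many rounds of disjoint moves chosen from a finite list. Afterwards all curves are simplicial, and every handle still has bounded size.

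**Step 4: surgery gives $(M,J)$.** Surgery on $\Lambda_0$ turns $\partial H$ into $\partial Z$. Give the knots $\tilde\gamma_e$ any framings, and perform the surgeries on them in the reverse order of the construction.

Let $e$ be the last remaining non-tree edge. No earlier cycle contains $e$. So the middle sphere $S_e$ of its tube meets the remaining link in exactly one point, which lies on $\tilde\gamma_e$. A regular neighbourhood of $S_e\cup\tilde\gamma_e$ is a punctured $S^1\times S^2$ in which the knot is $S^1\times\{\mathrm{pt}\}$. Any integral surgery turns this neighbourhood into a ball.

Cutting along $S_e$ and capping off the two spheres also replaces this same neighbourhood by a ball. Hence the surgered manifold, with the rest of the link, is homeomorphic to the graph sum with $e$ deleted, with the rest of the link unchanged.

At the end only the tree edges remain. The result is a connected sum of $M$ with 3-spheres, and $J'$ is the link $J$ in the summand $M$.

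**Step 5: counting crossings.** Let $\Sigma$ be an oriented ribbon surface with one disc for each 0-handle of $H$ and one band for each 1-handle. Cut $\partial H$ along the belt spheres, and cut $D_\Sigma$ along the spheres over the cocores of the bands. Both split into punctured 3-spheres, with the same incidence pattern.

Choose homeomorphisms between corresponding cutting spheres that are compatible with orientations and send the points of the link to points with distinct projections in $\operatorname{int}\Sigma$. They extend over the punctured 3-spheres. In each piece, isotope the tangle relative to its endpoints until it projects generically into $\operatorname{int}\Sigma$.

By Step 3, there are finitely many isomorphism types of pieces with their tangles and boundary identifications. So each piece contributes boundedly many crossings. There are $O(N)$ pieces, which proves part (1).

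**Step 6: the 4-manifold.** Let $V$ be $Z$ with 2-handles attached along the knots $\tilde\gamma_e$. By Step 4, $\partial V=M$.

A regular neighbourhood of $\tilde\gamma_e$ is a cyclic chain of $\ell_e$ balls of bounded size, and $\sum_e\ell_e=O(N)$. After a bounded subdivision, identify it with the product of an $\ell_e$-cycle and a triangle. Attach the product of the cone on that cycle and the triangle. This is a 2-handle with some framing and $O(\ell_e)$ simplices. Thus $\#V=O(N)$.

Attaching 3-handles and 4-handles to $Z_0$ recovers $W$. So, up to homotopy, $W\cup G$ is obtained from $Z$ by attaching cells of dimension at least 3, and $\pi_1Z=\pi_1(W\cup G)$. This group is a quotient of $\pi_1G$, which is normally generated by the cycles $\gamma_e$ with $e\in G$. Their lifts bound discs in $V$, so $V$ is simply connected. $\blacksquare$

## 8. Doubling, and the proof of Theorem A

**Lemma 5.** *If a link $\Gamma\subset D_\Sigma$ has $c$ crossings, then its exterior has stable map complexity at most $2c$.*

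*Proof.* Since $\Sigma$ is oriented and has nonempty boundary, there is an immersion $\iota\colon\Sigma\to\mathbb R^2$. The map $H_\Sigma\to\mathbb R^2$, $(x,s)\mapsto\iota(x)$, is a submersion. Its restriction to the boundary has only folds, and they lie over $\partial\Sigma$.

The doubling construction of [Iw, §3] replaces the collar coordinate $\lambda(x)-s^2$ by $t^2$. The double is therefore $\iota\circ q$, where $q\colon D_\Sigma\to\Sigma$ is the projection. Its only singularities are definite folds over $\partial\Sigma$, as the equation $\lambda=s^2+t^2$ shows.

We now modify $q$ near $\Gamma$. This is the smooth form of Turaev's shadow of a link projection. Over $\operatorname{int}\Sigma$ the map $q$ is a trivial circle bundle. So a thin tubular neighbourhood of $\Gamma$ has coordinates $(v,u,\theta)\in\Gamma\times(-\delta,\delta)^2$ in which
$$q(v,u,\theta)=\nu(v,u),$$
where $\nu$ is an immersed band around the projection of $\Gamma$.

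Choose a Morse function $h\colon(-\delta,\delta)^2\to(-\delta,\delta)$ that equals $u$ outside a compact set and has exactly two critical points, at different heights: a minimum at the origin and a saddle. Such a function is obtained by creating a cancelling pair. Define
$$q'(v,u,\theta)=\nu\bigl(v,h(u,\theta)\bigr)$$
in the tubular neighbourhood, and put $q'=q$ elsewhere.

The new singularities are definite folds along $\Gamma$ and indefinite folds along a parallel copy of $\Gamma$. For small $\delta$, the image of the indefinite folds in $\Sigma$ has exactly $c$ double points. Perturb $\iota$ so that the fold curves of $g=\iota\circ q'$ have normal crossings in $\mathbb R^2$. Then $g$ is stable and has no cusps.

The map $\iota$ is finite-to-one, so each connected component of a fibre of $g$ lies in a fibre of $q'$. At most $c$ components therefore contain two indefinite fold points. Hence $|\mathrm{II}^2(g)|+2|\mathrm{II}^3(g)|\le2c$. Deleting a small fibred neighbourhood of the definite folds $\Gamma$ gives the required map on the exterior. $\blacksquare$

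*Proof of Theorem A.* First let $M$ be hyperbolic. By (F2), $M$ is a Dehn filling of a manifold $E$ with empty or toral boundary that is triangulated with $n=O(\|M\|)$ tetrahedra.

On each boundary torus of $E$, choose an essential embedded edge cycle. Attach a coned disc along it, and then cone off the resulting 2-sphere. This gives a closed Dehn filling $\widehat M$ of $E$ with $O(n)$ tetrahedra.

In each new solid torus, take an embedded cycle of the dual graph that crosses the meridian disc once. Cut along that disc, it becomes a boundary-parallel arc in the coned ball, so it is a core of the solid torus. A link in the dual graph can be isotoped into the dual graph of the barycentric subdivision, so we may subdivide to make the triangulation simplicial. Thus $E$ is the exterior of a link $J$ in the dual graph of $\widehat M$.

By Theorem B, $E$ is a Dehn filling of the exterior of a link in some $D_\Sigma$ with $O(n\lg^3n)$ crossings. Hence so is $M$. Lemma 5 and (F3) give
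$$\operatorname{smc}(M)=O\bigl(\|M\|\lg^3\|M\|\bigr).$$

For general $M$, take the decomposition (F4) and reassemble the pieces using (F3). Gluing along a torus adds no vertices to a branched shadow, even when the torus is nonseparating. Indeed, the construction of [CT, §3] joins the two boundary circles of the shadow by an annulus. It realizes the gluing matrix by changing gleams and by attaching discs of gleam $\pm1$ along parallel circles. We may include at least one disc, and the discs can be oriented to satisfy the branching condition for any orientations at the two ends.

The Seifert pieces contribute zero. Summing over the hyperbolic pieces $N_i$ gives
$$\operatorname{smc}(M)\le\sum_i\operatorname{smc}(N_i)\le C\sum_i\|N_i\|\lg^3\|N_i\|\le C\,\|M\|\lg^3\|M\|.\qquad\blacksquare$$
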